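# The exact first-order complexity of strongly convex–strongly concave saddle-point problems

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to absolute constants, the dimension-free oracle complexity of smooth strongly convex–strongly concave saddle-point problems with general coupling. In terms of the block condition numbers $\kappa_x,\kappa_y$ and the coupling condition number $\kappa_{xy}$, it is

$$\Theta\Big(\big[\sqrt{\kappa_x}+\sqrt{\kappa_y}+\kappa_{xy}+\kappa_{xy}^{1/2}(\kappa_x\kappa_y)^{1/4}\big]\ln\tfrac1\varepsilon\Big).$$

The last term is absent from the lower bound of Zhang, Hong and Zhang, whose tightness was open. Nonlinear coupling is therefore polynomially harder than bilinear coupling.

We also characterize all achievable pairs $(N_x,N_y)$ of partial-gradient counts. Either count can be reduced to its bilinear value, but every algorithm satisfies

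$$N_xN_y=\Omega\big(\kappa_{xy}\sqrt{\kappa_x\kappa_y}\,\ln^2\tfrac1\varepsilon\big).$$

The lower bounds hold for arbitrary randomized algorithms. A deterministic method attains every point of the trade-off with no extra logarithmic factor. We also obtain the tight complexity of the convex–concave case.

## 1. Introduction

### 1.1 The problem

We consider $\min_{x\in\mathbb R^{d_x}}\max_{y\in\mathbb R^{d_y}}F(x,y)$. A differentiable function $F$ is *$(L_x,L_y,L_{xy})$-smooth* if

$$\begin{aligned}
\|\nabla_xF(x,y)-\nabla_xF(x',y')\|&\le L_x\|x-x'\|+L_{xy}\|y-y'\|,\\
\|\nabla_yF(x,y)-\nabla_yF(x',y')\|&\le L_{xy}\|x-x'\|+L_y\|y-y'\|.
\end{aligned}$$

If $F$ is also $\mu_x$-strongly convex in $x$ and $\mu_y$-strongly concave in $y$, put

$$\kappa_x=\frac{L_x}{\mu_x},\qquad \kappa_y=\frac{L_y}{\mu_y},\qquad \kappa_{xy}=\frac{L_{xy}}{\sqrt{\mu_x\mu_y}}.$$

After translating and rescaling the blocks, we may assume that the starting point is the origin and $\mu_x=\mu_y=1$. Denote the resulting class by $\mathcal F(\kappa_x,\kappa_y,\kappa_{xy})$.

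Write $z=(x,y)$ and $V_F=(\nabla_xF,-\nabla_yF)$. On this class $V_F$ is $1$-strongly monotone, so the unique saddle point $z^*$ satisfies

$$\|z-z^*\|\le\|V_F(z)\|\quad\text{for all }z.\tag{1}$$

The goal is to find $\hat z$ with

$$\|\hat z-z^*\|^2\le\varepsilon\|z^*\|^2.\tag{2}$$

An *$x$-call* at a point returns $F$ and $\nabla_xF$ there. A *$y$-call* returns $F$ and $\nabla_yF$. An algorithm is any measurable, adaptive, possibly randomized rule for choosing calls and an output. We make no span assumption and do not bound the queries. Throughout, $\Lambda=\ln(1/\varepsilon)$.

### 1.2 Previous results

Zhang, Hong and Zhang [17] proved the lower bound

$$\Omega\big((\sqrt{\kappa_x}+\sqrt{\kappa_y}+\kappa_{xy})\Lambda\big)\tag{3}$$

for deterministic methods; see also [4]. They left open whether it is tight. For bilinear coupling, this dependence on the condition numbers is attained [5, 8, 14].

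For general coupling, the best known upper bound is due to Wang and Li [15], improving on Lin, Jin and Jordan [9]. After their rescaling to $L_x=L_y$, it reads $O(\mathcal N\ln^3\kappa\,\ln(\kappa/\varepsilon))$, where $\kappa=\kappa_x+\kappa_y+\kappa_{xy}$ and

$$\mathcal N=\mathcal N(\kappa_x,\kappa_y,\kappa_{xy})=\sqrt{\kappa_x}+\sqrt{\kappa_y}+\kappa_{xy}+\kappa_{xy}^{1/2}(\kappa_x\kappa_y)^{1/4}.$$

Kovalev and Gasnikov [7] obtained the optimal rate when all three smoothness constants coincide; see [18] for a recent single-loop method in that setting. In general, a polynomial gap remained between (3) and $\mathcal N\Lambda$.

Another line of work treats $F=f(x)+H(x,y)-g(y)$ with convex–concave $H$ [5, 13]. It accelerates the dependence on $f$ and $g$, but is linear in the diagonal smoothness constants of $H$. In this setting Nguyen et al. [13] ask whether one run can give each partial-gradient oracle a budget determined by its own parameters. Their matching lower bounds are for bilinear subclasses. Luo, Rodomanov and Stich [10] study separate oracles in a distributed model and establish the optimal communication cost for gradient-span methods.

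### 1.3 New results

Define

$$\mathcal R=\Big\{(A,B):\ A\ge\sqrt{\kappa_x}+\kappa_{xy},\quad B\ge\sqrt{\kappa_y}+\kappa_{xy},\quad AB\ge\kappa_{xy}\sqrt{\kappa_x\kappa_y}\Big\}.$$

**Theorem 1.** There is an absolute constant $C$ such that the following holds for all $\kappa_x,\kappa_y\ge2$, $\kappa_{xy}>0$ and $0<\varepsilon\le1/4$.

**(a)** For every $(A,B)\in\mathcal R$, a deterministic algorithm attains (2) on $\mathcal F(\kappa_x,\kappa_y,\kappa_{xy})$ with at most $CA\Lambda$ $x$-calls and $CB\Lambda$ $y$-calls.

**(b)** Suppose that in every dimension some randomized algorithm makes at most $N_x$ $x$-calls and $N_y$ $y$-calls, and attains (2) with probability at least $1/2$ on every $F\in\mathcal F(\kappa_x,\kappa_y,\kappa_{xy})$ with $1/2\le\|z^*\|\le1$. Then

$$(CN_x/\Lambda,\ CN_y/\Lambda)\in\mathcal R.$$

The proof of (b) works for any fixed positive success probability. By Markov's inequality, it therefore also covers bounds on the expected numbers of calls.

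**Corollary 2.** Under the same hypotheses, suppose the two kinds of call cost $c_x,c_y>0$. The optimal total cost is

$$\Theta\Big(\Big[c_x(\sqrt{\kappa_x}+\kappa_{xy})+c_y(\sqrt{\kappa_y}+\kappa_{xy})+\sqrt{c_xc_y\kappa_{xy}}\,(\kappa_x\kappa_y)^{1/4}\Big]\Lambda\Big).$$

In particular, the gradient complexity is $\Theta(\mathcal N\Lambda)$.

*Proof.* Let $P=\kappa_{xy}\sqrt{\kappa_x\kappa_y}$. The lower bound follows from (b) and $c_xA+c_yB\ge2\sqrt{c_xc_yAB}$. For the upper bound, apply (a) with $A=\sqrt{\kappa_x}+\kappa_{xy}+\sqrt{Pc_y/c_x}$ and $B=\sqrt{\kappa_y}+\kappa_{xy}+\sqrt{Pc_x/c_y}$. ∎

For example, let $\kappa_x=\kappa_y=k$ and $\kappa_{xy}=\sqrt k$, and ignore logarithms. Bilinear problems need $k^{1/2}$ gradients, whereas general problems need $k^{3/4}$. A general problem can be solved with $O(k^{1/2})$ $x$-calls, but then $\Omega(k)$ $y$-calls are necessary. So the individually optimal budgets cannot be attained in one run, even with two blocks.

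Now drop strong convexity. Suppose $F$ is convex–concave and $(L_x,L_y,L_{xy})$-smooth, with a saddle point in $\mathcal B=\{\|x\|\le R_x\}\times\{\|y\|\le R_y\}$. Put

$$\operatorname{Gap}(x,y)=\max_{(x',y')\in\mathcal B}\,[F(x,y')-F(x',y)].$$

**Theorem 3.** Let $L_{xy}>0$ and $0<\varepsilon\le\min\{L_xR_x^2,L_yR_y^2\}/64$. The deterministic and randomized gradient complexities of attaining $\operatorname{Gap}\le\varepsilon$ are both

$$\Theta\left(\sqrt{\frac{L_xR_x^2}{\varepsilon}}+\sqrt{\frac{L_yR_y^2}{\varepsilon}}+\frac{\big(L_{xy}+L_{xy}^{1/2}(L_xL_y)^{1/4}\big)R_xR_y}{\varepsilon}\right).$$

All results concern dimension-free complexity. The hard instances have finite but large dimension, which we do not optimize.

### 1.4 Idea of the lower bound

In a bilinear chain the solution decays over about $\kappa_{xy}$ links, and an algorithm crosses each link in one call. We build a nonlinear link that acts almost like the bilinear one near the solution. However, it gives no gradient to the next junction while that junction is zero. The algorithm can reach the junction only along one of two long quadratic paths that run parallel to the link.

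The link is not convex–concave. Its defect involves only the differences between adjacent junctions, and the quadratic paths repair exactly this defect. Since the solution varies slowly, the paths barely affect it.

Section 2 shows that chain arguments apply to all randomized algorithms. Section 3 constructs the link, and Section 4 proves Theorem 1(b). Sections 5 and 6 prove Theorem 1(a) and Theorem 3.

## 2. From coordinate chains to randomized algorithms

In Sections 2–4, fix budgets $(N_x,N_y)$ satisfying the hypothesis of Theorem 1(b).

Let $I,J$ be disjoint finite sets. Call $h:\mathbb R^I\times\mathbb R^J\to\mathbb R$ *admissible* if it is convex–concave and $(\ell_x,\ell_y,\ell_{xy})$-smooth with

$$\ell_x<\kappa_x-1,\qquad \ell_y<\kappa_y-1,\qquad \ell_{xy}<\kappa_{xy}.$$

For $S\subseteq I\cup J$, let $\mathbb R^S$ be the corresponding coordinate subspace and $P_S$ the projection onto it. Define

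$$\Gamma_x(S)=S\cup\{i\in I:\ \partial_ih(\xi)\ne0\text{ for some }\xi\in\mathbb R^S\}.$$

Define $\Gamma_y$ in the same way using $J$, and let $\Gamma(S)=\Gamma_x(S)\cup\Gamma_y(S)$. These maps preserve inclusion.

The *reachable set* $K$ is the union of all sets obtained from $\emptyset$ by at most $N_x$ applications of $\Gamma_x$ and at most $N_y$ applications of $\Gamma_y$, in any order.

**Lemma 4.** Let $h$ be admissible, and let $\zeta$ be the saddle point of $h+\frac12\|x\|^2-\frac12\|y\|^2$. Then

$$\|P_{K^c}\zeta\|^2\le\varepsilon\|\zeta\|^2.$$

Randomly embedding a function that ignores small coordinates is a standard technique [2, 16]. The proof below gives any admissible $h$ this property, at an arbitrarily small cost in its constants, by averaging over many scales.

*Proof.* Suppose the inequality fails. Replacing $h$ by $c^2h(\cdot/c)$, we may assume $\|\zeta\|=3/4$. Let $D=|I|+|J|$. Constants in this proof may depend on $h$ and $D$, but not on the quantities $\tau,M,d$ introduced below.

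Let $W$ be a random $2d\times D$ matrix with independent columns $w_i$. For $i\in I$, the column is $N(0,\mathrm{Id}/d)$ in $\mathbb R^d\times\{0\}$. For $i\in J$, it is $N(0,\mathrm{Id}/d)$ in $\{0\}\times\mathbb R^d$. For $z\in\mathbb R^{2d}$, write

$$\xi=W^\top z,\qquad \varrho=\sqrt{1+\|z\|^2}.$$

**Step 1: one scale.** Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. For $0<\tau\le1$, put

$$\lambda_S(z)=\prod_{i\in S}\chi\Big(\frac{\xi_i}{\tau\varrho}\Big)\prod_{i\notin S}\Big(1-\chi\Big(\frac{\xi_i}{\tau\varrho}\Big)\Big),\qquad h_\tau(z)=\sum_S\lambda_S(z)\,h(P_{\Gamma(S)}\xi).$$

We claim that there is a constant $C_h$ such that, whenever $\|W\|\le2$,

$$\|\nabla h_\tau(z)-W\nabla h(\xi)\|\le C_h\tau\varrho,\qquad \nabla h_\tau\text{ is }C_h\text{-Lipschitz}.\tag{4}$$

The weights $\lambda_S$ sum to one. Hence $h_\tau(z)-h(\xi)=\sum_S\lambda_S(z)e_S(\xi)$, where $e_S(\xi)=h(P_{\Gamma(S)}\xi)-h(\xi)$.

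By the definition of $\Gamma$, both $e_S$ and its Lipschitz gradient vanish on $\mathbb R^S$. On the support of $\lambda_S$ we have $\operatorname{dist}(\xi,\mathbb R^S)\le2\sqrt D\,\tau\varrho$. On that support, therefore,

$$|e_S|=O((\tau\varrho)^2),\qquad\|\nabla e_S\|=O(\tau\varrho).$$

Also $\|\nabla\varrho\|\le1$ and $\|\nabla^2\varrho\|\le1/\varrho$, and the derivatives of $\chi(\xi_i/(\tau\varrho))$ vanish unless $|\xi_i|\le2\tau\varrho$. This gives

$$\|\nabla\lambda_S\|=O((\tau\varrho)^{-1}),\qquad\|\nabla^2\lambda_S\|=O((\tau\varrho)^{-2}).$$

The product rule now yields (4).

**Step 2: averaging over scales.** Let $M$ be a large integer. Put $\mathcal T=\{4^{-M-1},\dots,4^{-2M}\}$, $\tau_*=4^{-2M}$ and $\delta=C_hD/M$. Define

$$F(z)=\frac{1+\delta}2\big(\|x\|^2-\|y\|^2\big)+\frac1M\sum_{\tau\in\mathcal T}h_\tau(z).$$

Work on the event $\mathcal G=\{\|W^\top W-\mathrm{Id}\|\le1/M\}$, and fix $z$. The intervals $[\tau,2\tau]$, $\tau\in\mathcal T$, are disjoint. So at most $D$ of them contain one of the numbers $|\xi_i|/\varrho$.

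For every other $\tau$, the function $h_\tau$ agrees near $z$ with $h(PW^\top\cdot)$ for a fixed coordinate projection $P$. Such a function is convex–concave, and its smoothness constants are at most $1+1/M$ times those of $h$. By (4), the exceptional scales together contribute a function with $\delta$-Lipschitz gradient.

Thus, near every point, $F$ is $1$-strongly convex–concave with smoothness constants at most $(1+\ell_x,1+\ell_y,\ell_{xy})+O(1/M)$. These local properties imply the global ones. For large $M$ we get $F\in\mathcal F(\kappa_x,\kappa_y,\kappa_{xy})$.

Since $V_h(\zeta)=-\zeta$, estimate (4) gives $\|V_F(W\zeta)\|=O(1/M)$. By (1),

$$\|z^*-W\zeta\|=O(1/M).\tag{5}$$

In particular, $1/2\le\|z^*\|\le1$ for large $M$.

**Step 3: what the algorithm learns.** The average of the $h_\tau$ has the form $\Psi(\xi,\varrho)$, where the function $\Psi$ does not depend on $W$. Hence

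$$\nabla_xF(z)=\Big(1+\delta+\frac{\partial_\varrho\Psi}{\varrho}\Big)x+\sum_{i\in I}(\partial_i\Psi)\,w_i,\tag{6}$$

with a similar formula for $\nabla_yF$.

Suppose $|\xi_i|<\tau_*\varrho$ for all $i\notin S$. Near $(\xi,\varrho)$, only subsets of $S$ have nonzero weight, and these weights do not depend on any $\xi_i$ with $i\notin S$. Therefore

$$\partial_i\Psi(\xi,\varrho)=0\quad\text{for all }i\notin\Gamma(S).\tag{7}$$

Run the algorithm against the following simulated oracle. Start with $S_0=\emptyset$. At call $t$, set $S_t=\Gamma_x(S_{t-1})$ or $\Gamma_y(S_{t-1})$ according to the type of call. Return the true value, and the gradient formula with its sum restricted to $i\in S_t$.

We may assume that exactly $N=N_x+N_y$ calls are made, at points $z_1,\dots,z_N$. Write $z_{N+1}$ for the output.

Let $\mathcal H_t$ consist of the random seed, the vectors $W^\top z_s$ for $s\le t$, and the columns $w_i$ for $i\in S_t$. It determines the simulated answers so far, and hence $z_{t+1}$ and the type of the next call. Apart from the seed, it consists of adaptively chosen linear measurements of the Gaussian columns.

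Given $\mathcal H_t$, for $i\in I\setminus S_t$, the component of $w_i$ orthogonal to $x_1,\dots,x_t$ is therefore still centered Gaussian with variance $1/d$ in each direction. The same holds for $i\in J\setminus S_t$, with $y_1,\dots,y_t$.

Apply Gram–Schmidt separately to $(x_t)$ and $(y_t)$. Let $o_t$ be the pair of new unit vectors at time $t$, with zero in place of a dependent vector. Then

$$\mathbb E\sum_{t=1}^{N+1}\ \sum_{i\notin S_{t-1}}\langle w_i,o_t\rangle^2\le\frac{D(N+1)}d.$$

Let $\mathcal G'$ be the event that the double sum is at most $\tau_*^2$. The sets $S_t$ increase, so on $\mathcal G'$ the Cauchy–Schwarz inequality gives

$$|\langle w_i,z_t\rangle|\le\tau_*\|z_t\|\qquad(t\le N+1,\ i\notin S_{t-1}).\tag{8}$$

By (7), on $\mathcal G'$ every simulated answer is the true answer.

**Step 4: conclusion.** Suppose that $\mathcal G\cap\mathcal G'$ occurs and the output $\hat z$ satisfies (2). Then $\|\hat z\|\le2$. Since $S_N\subseteq K$, estimates (5) and (8) give

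$$\|W\|\,\|\hat z-z^*\|\ge\|P_{K^c}W^\top(\hat z-z^*)\|\ge\|P_{K^c}\zeta\|-O(1/M).$$

By (2) and (5), the left side is at most $\sqrt\varepsilon\,\|\zeta\|+O(1/M)$. This is impossible for a sufficiently large $M$, chosen independently of $d$.

So the algorithm fails on $\mathcal G\cap\mathcal G'$. For this $M$, the law of large numbers and Markov's inequality give $\Pr(\mathcal G\cap\mathcal G')\to1$ as $d\to\infty$. This contradicts the assumed success probability. ∎

We will use approximate saddle points. Suppose that $h_T$, $T\to\infty$, are admissible with reachable sets $K_T$. Suppose also that the points $\tilde\zeta_T$ have norms bounded away from zero and that $\|\tilde\zeta_T+V_{h_T}(\tilde\zeta_T)\|\to0$. Then (1) and Lemma 4 give

$$\varepsilon\ \ge\ \limsup_{T\to\infty}\frac{\|P_{K_T^c}\tilde\zeta_T\|^2}{\|\tilde\zeta_T\|^2}.\tag{9}$$

## 3. A hidden bilinear link

Write $Z=(X,Y)\in\mathbb R^2$, $Z'=(X',Y')\in\mathbb R^2$ and $w=(p,q)=Z-Z'$. Let $|w|$ be the Euclidean norm.

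**Lemma 5.** There are a constant $a>0$ and functions $\Phi(Z,Z')$ and $E(w)$ with Lipschitz gradients such that:

1. $\nabla_{Z'}\Phi(Z,0)=0$ for every $Z$, and $\nabla\Phi(0,0)=0$.
2. $\Phi+\frac a2(p^2-q^2)$ is convex in $(X,X')$ and concave in $(Y,Y')$.
3. $\Phi=XY'-YX'+E(w)$ whenever $\min\{X',Y'\}\ge6|w|$.

*Proof.* Define

$$Q(w)=2(q-p)|w|,\qquad r(w)=2|w|+\frac{2p(p-q)}{|w|}-q,\qquad \bar r(p,q)=r(q,p),$$

with $r(0)=0$. Direct differentiation gives

$$\partial_pQ=-q-r,\qquad\partial_qQ=p+\bar r.\tag{10}$$

Since $-\frac14|w|^2\le p(p-q)\le\frac32|w|^2$, we have

$$\tfrac12|w|\le r,\ \bar r\le6|w|.\tag{11}$$

For $r\ge0$, let

$$\psi(s,r)=\tfrac12(r-s)_+^2+\tfrac12(-r-s)_+^2-\tfrac12r^2=\begin{cases}-\tfrac12r^2,&s\ge r,\\ \tfrac12s^2-rs,&|s|\le r,\\ s^2+\tfrac12r^2,&s\le-r.\end{cases}$$

Put $(s,t)=Z'$, and define $\Phi(Z,Z')=g(s,t,p,q)$ by

$$g=pt-qs+Q(w)+\psi(s,r(w))-\psi(t,\bar r(w)).\tag{12}$$

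The function $g$ is continuous and positively homogeneous of degree two.

*Smoothness.* Away from the plane $w=0$, the function $g$ has a locally Lipschitz gradient. It is smooth there off the hypersurfaces $|s|=r$ and $|t|=\bar r$.

We claim that its second derivatives are bounded by an absolute constant $C_0$. The functions $Q,r^2,\bar r^2$ are homogeneous of degree two and smooth off the origin, so their Hessians are bounded. Likewise $\nabla r$ and $\nabla\bar r$ are bounded. The only remaining nonconstant terms are $s\nabla^2r$ and $t\nabla^2\bar r$. The first occurs only where $|s|\le r\le6|w|$, and $\|\nabla^2r\|=O(1/|w|)$. The second is handled in the same way.

Segments avoiding the plane $w=0$ are dense among all segments in $\mathbb R^4$. Hence $\nabla g$ is Lipschitz off that plane. By continuity, $g$ has a Lipschitz gradient on all of $\mathbb R^4$.

*Property 1.* We have $\nabla_{Z'}\Phi=(\partial_sg-\partial_pg,\ \partial_tg-\partial_qg)$. At $s=t=0$ and $w\ne0$, the middle formula for $\psi$ applies, so

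$$\partial_sg=-q-r,\qquad\partial_pg=\partial_pQ,\qquad\partial_tg=p+\bar r,\qquad\partial_qg=\partial_qQ.$$

Both differences vanish by (10). At the origin, $\nabla g=0$ by homogeneity.

*Property 2.* In the three regions defining $\psi(s,r)$, the pair $(\partial_{ss}g,\partial_{sp}g)$ equals

$$(0,0),\qquad(1,-\partial_pr),\qquad(2,0),$$

respectively. Also $|\partial_{sp}g|,|\partial_{pp}g|\le C_0$. Take $a=C_0+C_0^2$. Then the Hessian of $g+\frac a2p^2$ in $(s,p)$ is positive semidefinite almost everywhere. By mollification, this function is convex in $(s,p)$ for every $(t,q)$.

The same argument shows that $-g+\frac a2q^2$ is convex in $(t,q)$. Finally, $(s,p)$ is a linear function of $(X,X')$, and $(t,q)$ is a linear function of $(Y,Y')$.

*Property 3.* We have $pt-qs=XY'-YX'$. By (11), the claim holds with $E=Q-\frac12r^2+\frac12\bar r^2$. ∎

## 4. Proof of Theorem 1(b)

### 4.1 The individual bounds

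These follow from (9) and the classical chains [11, 17].

First take $h=\frac\ell2\sum_{i=1}^T(x_i-x_{i-1})^2$, with the constant $x_0=1$, a dummy variable $y$, and $\ell=\kappa_x/10$. It is admissible because $4\ell<\kappa_x-1$.

Let $\rho\in(0,1)$ solve $\rho^{-1/2}-\rho^{1/2}=\ell^{-1/2}$. The point $x_i=\rho^i$, $y=0$ satisfies every saddle equation except the last, whose residual is $O(\rho^T)$. Only $x_1,\dots,x_{N_x}$ are reachable, so (9) gives $\varepsilon\ge\rho^{2N_x}$. Since $\ln(1/\rho)\le\ell^{-1/2}$, we obtain $N_x\ge\sqrt\ell\,\Lambda/2$.

Next take $h=\ell\sum_{i=1}^Tx_i(y_i-y_{i-1})$, with the constant $y_0=1$ and $\ell=\kappa_{xy}/3$. This function is also admissible.

Let $\rho\in(0,1)$ solve $\rho^{-1}-\rho=1/\ell$. The point $x_i=\rho^{2i-1}$, $y_i=\rho^{2i}$ again has residual tending to zero. Only the $x_i,y_i$ with $i\le N_x$ are reachable, so $\varepsilon\ge\rho^{4N_x}$. Since $2\ln(1/\rho)\le1/\ell$, we obtain $N_x\ge\ell\Lambda/2$.

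Exchanging the players gives the corresponding bounds on $N_y$. So, for an absolute constant $c>0$,

$$N_x\ge c(\sqrt{\kappa_x}+\kappa_{xy})\Lambda,\qquad N_y\ge c(\sqrt{\kappa_y}+\kappa_{xy})\Lambda.\tag{13}$$

### 4.2 The nonlinear chain

**Proposition 6.** There are absolute constants $\sigma_0,C_1>0$ with the following property. Let $n,m\ge1$ be integers, and let $\sigma_x,\sigma_y\in(0,\sigma_0]$ satisfy

$$\sigma_x^2\kappa_x\ge C_1n^2,\qquad\sigma_y^2\kappa_y\ge C_1m^2,\qquad\sigma_x\sigma_y\kappa_{xy}\ge C_1.\tag{14}$$

Then

$$\frac{N_x}n+\frac{N_y}m+1\ \ge\ \frac{\Lambda}{32\,\sigma_x\sigma_y}.\tag{15}$$

Inserting quadratic paths to slow down a chain is an idea used in [2]. Here the paths run in parallel with the links of Lemma 5.

*Proof.* **The instance.** Take scalars $X_0,\dots,X_{nT}$ and $Y_0,\dots,Y_{mT}$. Call $Z_k=(X_{nk},Y_{mk})$ the $k$-th *junction*. Define

$$G=\sum_{k=0}^{T-1}\Phi(Z_k,Z_{k+1})+\frac{an}2\sum_{i=1}^{nT}(X_i-X_{i-1})^2-\frac{am}2\sum_{j=1}^{mT}(Y_j-Y_{j-1})^2.$$

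The optimization variables are the rescaled coordinates

$$x_i=\begin{cases}\sigma_xX_i,&n\mid i,\\ \sigma_xX_i/\sqrt n,&n\nmid i,\end{cases}\qquad\qquad y_j=\begin{cases}\sigma_yY_j,&m\mid j,\\ \sigma_yY_j/\sqrt m,&m\nmid j.\end{cases}$$

Let

$$h(x,y)=G+\frac12\sum_{k=1}^{T-1}\big(\nu_kx_{nk}^2-\nu_k'y_{mk}^2\big)+bx_0+b'y_0.$$

The numbers $\nu_k,\nu_k'\in[3,15]$ and $b,b'\in\mathbb R$ are chosen below.

**Admissibility.** By Cauchy–Schwarz, the quadratic form

$$n\sum_{i=nk+1}^{n(k+1)}(X_i-X_{i-1})^2-(X_{nk}-X_{n(k+1)})^2$$

is nonnegative, hence convex. The same holds for the $Y$-path. By Lemma 5(2), $h$ is convex–concave.

Each junction appears in at most two links. So the sum of the links has an $O(1)$-Lipschitz gradient in the junctions, and is $O(\sigma_x^{-2},\sigma_y^{-2},(\sigma_x\sigma_y)^{-1})$-smooth in $(x,y)$.

The two path terms have Hessian norms at most $4an^2/\sigma_x^2$ and $4am^2/\sigma_y^2$, and they do not couple $x$ with $y$. For a suitable absolute constant $C_1$, the smoothness constants of $h$ are therefore at most

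$$\frac{C_1}3\left(\frac{n^2}{\sigma_x^2},\ \frac{m^2}{\sigma_y^2},\ \frac1{\sigma_x\sigma_y}\right).$$

By (14) and $\kappa_x,\kappa_y\ge2$, the function $h$ is admissible.

**The reachable set.** Let $S(i,j)$ consist of the coordinates $x_0,\dots,x_i,y_0,\dots,y_j$. Suppose that $nk\le i<n(k+1)$ and $mk\le j<m(k+1)$, with $k<T$.

At a point supported in $S(i,j)$, all junctions after $Z_k$ vanish. By Lemma 5(1), the links contribute no gradient outside $S(i,j)$. Neither do the diagonal and linear terms. Hence

$$\Gamma_x(S(i,j))\subseteq S(i+1,j),\qquad\Gamma_y(S(i,j))\subseteq S(i,j+1).$$

Start from $S(0,0)$. Whenever either index reaches the next junction, enlarge the set so that both indices are at that junction. Each such advance requires $n$ applications of $\Gamma_x$ or $m$ applications of $\Gamma_y$ since the previous one. Therefore $K$ contains no coordinate of $Z_k$ for

$$k\ge k_0:=\lfloor N_x/n+N_y/m\rfloor+1.\tag{16}$$

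**A slowly decaying solution.** Assume $\sigma_0\le1/10$. Put $\delta=4\sigma_x\sigma_y$ and $\rho=1-\delta\ge1/2$. We define a point $\tilde\zeta$ whose junctions are

$$Z_k=\rho^k(\sigma_y,\sigma_x).$$

Its differences $w_k=(p_k,q_k)=Z_k-Z_{k+1}=\delta Z_k$ satisfy

$$6|w_k|\le48\sigma_0^2\rho^k\min\{\sigma_x,\sigma_y\}<\rho^{k+1}\min\{\sigma_x,\sigma_y\}.$$

So the formula in Lemma 5(3) holds for every link in a neighborhood of this point.

With the junctions fixed, choose the $X_i$ with $nk<i<n(k+1)$ to minimize

$$\frac{an}2\sum_{i=nk+1}^{n(k+1)}(X_i-X_{i-1})^2+\frac{\sigma_x^2}{2n}\sum_{nk<i<n(k+1)}X_i^2.$$

Choose the remaining $Y_j$ analogously. Then the saddle equations of $h+\frac12\|x\|^2-\frac12\|y\|^2$ hold at all coordinates between junctions.

Clipping to $[0,X_{nk}]$ does not increase this strictly convex objective, so $0\le X_i\le X_{nk}$. Write $t_i=an(X_{i-1}-X_i)$. Stationarity gives $t_i-t_{i+1}=\sigma_x^2X_i/n$ between junctions. The mean of $t_{nk+1},\dots,t_{n(k+1)}$ is $ap_k$. Hence

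$$|t_i-ap_k|\le\sigma_x^2X_{nk}\qquad(nk<i\le n(k+1)).\tag{17}$$

Now fix $1\le k<T$, and let $u=\sigma_x^2X_{nk}=\sigma_x^2\sigma_y\rho^k$. By Lemma 5(3),

$$\begin{aligned}\frac{\partial G}{\partial X_{nk}}={}&\big[Y_{m(k+1)}-Y_{m(k-1)}\big]\\&+\big[\partial_pE(w_k)-\partial_pE(w_{k-1})+a(p_k-p_{k-1})\big]\\&+\big[(t_{nk+1}-ap_k)-(t_{nk}-ap_{k-1})\big].\end{aligned}$$

We bound the three brackets.

- The first equals $-(\rho^{-1}-\rho)\rho^k\sigma_x$. Since $\rho^{-1}-\rho\in[2\delta,3\delta]$, it lies in $[-12u,-8u]$.
- The second is $O(|w_k-w_{k-1}|)$, and $|w_k-w_{k-1}|=\delta^2|Z_{k-1}|\le64\sigma_0^2u$. Fix $\sigma_0$ so small that this bracket has absolute value at most $u$.
- By (17), the third has absolute value at most $(1+\rho^{-1})u\le3u$.

Thus $\partial G/\partial X_{nk}\in[-16u,-4u]$. The saddle equation at this coordinate is

$$\partial G/\partial X_{nk}+(1+\nu_k)u=0,$$

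and it holds for some $\nu_k\in[3,15]$.

The expression for $-\partial G/\partial Y_{mk}$ has the same form, with the roles of the two paths exchanged and $-\partial_qE$ in place of $\partial_pE$. It determines $\nu_k'\in[3,15]$.

Choose $b,b'$ so that the two equations at $Z_0$ hold. Only the equations at $Z_T$ remain. Their residuals are $O(\rho^T)$ as $T\to\infty$, so (9) applies.

**The tail.** At $\tilde\zeta$ we have $x_{nk}=y_{mk}=\sigma_x\sigma_y\rho^k$. The $x$-coordinates strictly between junctions $k$ and $k+1$ have total squared norm at most $x_{nk}^2$, and likewise for $y$. So

$$\|\tilde\zeta\|^2\le\frac{4\sigma_x^2\sigma_y^2}{1-\rho^2},\qquad\|P_{K^c}\tilde\zeta\|^2\ge2\sigma_x^2\sigma_y^2\sum_{k=k_0}^T\rho^{2k},$$

where the second bound uses (16). Now (9) gives $\varepsilon\ge\frac12\rho^{2k_0}$. Since $\varepsilon\le1/4$ and $\ln(1/\rho)\le2\delta$,

$$\frac\Lambda2\le\ln\frac1{2\varepsilon}\le4k_0\delta=16k_0\sigma_x\sigma_y.$$

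This proves (15). ∎

### 4.3 The product bound

Let $A=N_x/\Lambda$ and $B=N_y/\Lambda$, and put

$$\eta=\frac{AB}{\kappa_{xy}\sqrt{\kappa_x\kappa_y}}.$$

In view of (13), it remains to bound $\eta$ below by an absolute constant. Set

$$s=\frac{C_1}{\kappa_{xy}},\qquad n=\lceil128sA\rceil,\qquad m=\lceil128sB\rceil,\qquad s_x=n\sqrt{\frac{C_1}{\kappa_x}},\qquad s_y=m\sqrt{\frac{C_1}{\kappa_y}}.$$

By (13), $A,B\ge c\kappa_{xy}$, so $n=O(A/\kappa_{xy})$ and $m=O(B/\kappa_{xy})$. Also $A\ge c\sqrt{\kappa_x}$ and $B\ge c\sqrt{\kappa_y}$. It follows that

$$s=O(\eta),\qquad s_x=O(\eta),\qquad s_y=O(\eta),\qquad s_xs_y=O(\eta s).$$

Suppose $\eta$ is below a sufficiently small absolute constant. Then $s_x,s_y\le\sigma_0$ and $s_xs_y\le s\le\min\{\sigma_0^2,1/128\}$. By continuity there are $\sigma_x\in[s_x,\sigma_0]$ and $\sigma_y\in[s_y,\sigma_0]$ with $\sigma_x\sigma_y=s$.

These values satisfy (14). But $\Lambda\ge1$, so

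$$\frac{N_x}n+\frac{N_y}m+1\le\frac{3\Lambda}{128s}<\frac\Lambda{32s}.$$

This contradicts (15) and proves Theorem 1(b). ∎

## 5. Proof of Theorem 1(a)

Fix $\beta_x,\beta_y\ge1$ with $\sqrt{\beta_x\beta_y}\ge2\kappa_{xy}$. We first implement an approximate proximal step. We then show that $O(\sqrt{\beta_x\beta_y}\,\Lambda)$ such steps suffice.

### 5.1 A decoupled proximal step

We use one published result [6, 12]. Let $\phi$ be convex with $L$-Lipschitz gradient and a minimizer $x^\circ$. Starting from $\bar x$, run $k$ steps of the fast gradient method followed by $k$ steps of OGM-G. This uses $O(k)$ gradients and returns $x$ with

$$\|\nabla\phi(x)\|=O\big(L\|\bar x-x^\circ\|/k^2\big).\tag{18}$$

The following way of decoupling the players is the one used in [10].

**Lemma 7.** Given $\bar z=(\bar x,\bar y)$, one can compute a point $z$ and $g=(g_x,g_y)=V_F(z)$ such that

$$\langle g,\bar z-z\rangle\ge\frac{\|g_x\|^2}{2\beta_x}+\frac{\|g_y\|^2}{2\beta_y}.\tag{19}$$

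This takes $O(\sqrt{1+\kappa_x/\beta_x})$ $x$-calls and $O(\sqrt{1+\kappa_y/\beta_y})$ $y$-calls.

*Proof.* Apply (18) to $\phi(x)=F(x,\bar y)+\frac{\beta_x}2\|x-\bar x\|^2$. Within the stated budget we obtain $\|\nabla\phi(x)\|\le\frac{\beta_x}3\|\bar x-x^\circ\|$. Strong convexity gives $\|x-x^\circ\|\le\|\nabla\phi(x)\|/\beta_x$. By the triangle inequality,

$$\|\nabla\phi(x)\|\le\tfrac12\beta_x\|x-\bar x\|.$$

Compute $y$ in the same way from $-F(\bar x,y)+\frac{\beta_y}2\|y-\bar y\|^2$. Then evaluate $g$ at $z=(x,y)$.

Put $r_x=\sqrt{\beta_x}\|x-\bar x\|$ and $r_y=\sqrt{\beta_y}\|y-\bar y\|$. Since $\kappa_{xy}\le\frac12\sqrt{\beta_x\beta_y}$, both

$$\frac{\|g_x+\beta_x(x-\bar x)\|}{\sqrt{\beta_x}}\qquad\text{and}\qquad\frac{\|g_y+\beta_y(y-\bar y)\|}{\sqrt{\beta_y}}$$

are at most $(r_x+r_y)/2$. The sum of their squares is therefore at most $r_x^2+r_y^2$. Expanding the squares gives (19). ∎

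### 5.2 The outer iteration

Exchanging the players if necessary, assume $\beta_x\le\beta_y$. Set

$$\theta=\frac1{4\beta_x},\qquad\gamma_0=\frac{2\beta_y}{\beta_x},\qquad u_0=0,\qquad v_0=c_0=0.$$

At iteration $k\ge0$, define

$$\pi_k=(1-\theta)^k,\qquad\alpha_k=\sqrt{\gamma_k/\gamma_0},\qquad\eta_k=\theta\alpha_k,\qquad\omega_k=\alpha_k+(1-\alpha_k)\pi_k.$$

Apply Lemma 7 at

$$\bar z_k=(u_k,\bar y_k),\qquad\bar y_k=(1-\alpha_k)c_k+\omega_kv_k,$$

to get $z_k=(x_k,y_k)$ and $g=V_F(z_k)$. Then update

$$\begin{aligned}
u_{k+1}&=(1-\theta)u_k+\theta x_k-2\theta g_x,\\
c_{k+1}&=(1-\theta)c_k+\theta y_k,\\
\gamma_{k+1}&=(1-\eta_k)\gamma_k+\eta_k,\\
v_{k+1}&=\big[(1-\eta_k)\gamma_kv_k+\eta_ky_k-\theta\omega_kg_y\big]/\gamma_{k+1}.
\end{aligned}$$

The output after $k$ iterations is $(u_k,v_k)$.

By induction, $1<\gamma_k\le\gamma_0$ and $\gamma_{k+1}\ge(1-\theta)\gamma_k$. Hence $\pi_k\le\alpha_k^2\le\alpha_k\le1$, and so

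$$\omega_k\le2\alpha_k.\tag{20}$$

**Lemma 8.** For every $k$,

$$\|(u_k,v_k)-z^*\|^2\le4(\gamma_k-1)\|z^*\|^2.$$

*Proof.* Write $F^*=F(z^*)$. For the analysis only, put $\tilde c_k=c_k+\pi_ky^*$. Then $\tilde c_0=y^*$ and $\tilde c_{k+1}=(1-\theta)\tilde c_k+\theta y_k$. Define

$$\Delta_k=\sup_x\Big\{F^*-F(x,\tilde c_k)+\tfrac14\|x-u_k\|^2\Big\},\qquad\mathcal E_k=\Delta_k+\frac{\gamma_k}2\|v_k-y^*\|^2.$$

The supremum is finite by strong convexity. Taking $x=x^*$ shows that

$$\mathcal E_k\ge\tfrac14\|(u_k,v_k)-z^*\|^2.$$

Since $F(x,y^*)\ge F^*+\frac12\|x-x^*\|^2$, we have $\Delta_0\le\frac12\|x^*\|^2$. As $\gamma_0\ge2$, this gives $\mathcal E_0\le(\gamma_0-1)\|z^*\|^2$. Moreover, $\gamma_{k+1}-1=(1-\eta_k)(\gamma_k-1)$. It therefore suffices to prove

$$\mathcal E_{k+1}\le(1-\eta_k)\mathcal E_k.\tag{21}$$

Drop the index $k$ from everything except $x_k,y_k,z_k$, and mark the next iterate by $+$.

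The points $u^+$ and $v^+$ minimize the left sides of the next two inequalities. For all $x$ and $y$,

$$\tfrac{1-\theta}4\|x-u\|^2+\tfrac\theta4\|x-x_k\|^2+\theta\langle g_x,x-u\rangle\ge\tfrac14\|x-u^+\|^2-2\theta^2\|g_x\|^2,\tag{22}$$

$$\tfrac{(1-\eta)\gamma}2\|y-v\|^2+\tfrac\eta2\|y-y_k\|^2+\theta\omega\langle g_y,y-v\rangle\ge\tfrac{\gamma^+}2\|y-v^+\|^2-\tfrac{\theta^2\omega^2}\gamma\|g_y\|^2.\tag{23}$$

In each case, the minimum value is bounded below by dropping the middle term and using $\eta\le\theta\le1/2$.

Concavity in $y$, the definition of $\Delta$, and strong convexity in $x$ give

$$\begin{aligned}F(x,\tilde c^+)\ge{}&(1-\theta)\big[F^*-\Delta+\tfrac14\|x-u\|^2\big]\\&+\theta\big[F(z_k)+\langle g_x,x-x_k\rangle+\tfrac14\|x-x_k\|^2\big].\end{aligned}$$

Combining this with (22),

$$\Delta^+\le(1-\theta)\Delta+\theta\big(F^*-F(z_k)\big)-\theta\langle g_x,u-x_k\rangle+2\theta^2\|g_x\|^2.\tag{24}$$

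Next, strong concavity of $F(x_k,\cdot)$ gives

$$\begin{aligned}F^*-\Delta&\le F(x_k,\tilde c)\le F(z_k)-\langle g_y,\tilde c-y_k\rangle,\\ F^*&\le F(x_k,y^*)\le F(z_k)-\langle g_y,y^*-y_k\rangle-\tfrac12\|y^*-y_k\|^2.\end{aligned}$$

Average these with weights $1-\alpha$ and $\alpha$, and use

$$(1-\alpha)\tilde c+\alpha y^*=\bar y+\omega(y^*-v).$$

Substituting the result into (24) yields

$$\Delta^+\le(1-\eta)\Delta-\theta\langle g,\bar z-z_k\rangle+2\theta^2\|g_x\|^2-\theta\omega\langle g_y,y^*-v\rangle-\tfrac\eta2\|y^*-y_k\|^2.$$

Adding (23) at $y=y^*$, we obtain

$$\mathcal E^+\le(1-\eta)\mathcal E-\theta\Big[\langle g,\bar z-z_k\rangle-2\theta\|g_x\|^2-\frac{\theta\omega^2}\gamma\|g_y\|^2\Big].$$

Here $2\theta=1/(2\beta_x)$. By (20), $\theta\omega^2/\gamma\le4\theta/\gamma_0=1/(2\beta_y)$. So the bracket is nonnegative by (19), which proves (21). ∎

### 5.3 Counting calls

Put $d_k=\gamma_k-1$ and $\bar\eta=\theta/\sqrt{\gamma_0}=(32\beta_x\beta_y)^{-1/2}$. Then $d_{k+1}=(1-\bar\eta\sqrt{1+d_k})\,d_k$. It follows that

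$$d_{k+1}^{-1/2}\ge d_k^{-1/2}+\bar\eta/2,\qquad d_{k+1}\le(1-\bar\eta)d_k.$$

The first inequality gives $d_k\le1$ after $\lceil2/\bar\eta\rceil$ iterations. The second gives $d_k\le\varepsilon/4$ after $\lceil\bar\eta^{-1}\ln(4/\varepsilon)\rceil$ more.

By Lemmas 7 and 8, the method attains (2) with

$$N_x=O\big((\sqrt{\beta_x\beta_y}+\sqrt{\kappa_x\beta_y})\Lambda\big),\qquad N_y=O\big((\sqrt{\beta_x\beta_y}+\sqrt{\kappa_y\beta_x})\Lambda\big).$$

Given $(A,B)\in\mathcal R$, choose

$$1\le\sqrt{\beta_x}\le\frac B{\sqrt{\kappa_y}},\qquad1\le\sqrt{\beta_y}\le\frac{2A}{\sqrt{\kappa_x}},\qquad\sqrt{\beta_x\beta_y}=\max\{1,2\kappa_{xy}\}.$$

This is possible because both intervals are nonempty and $2AB/\sqrt{\kappa_x\kappa_y}\ge\max\{1,2\kappa_{xy}\}$. With this choice, $N_x=O(A\Lambda)$ and $N_y=O(B\Lambda)$. This proves Theorem 1(a). ∎

## 6. Proof of Theorem 3

Rescale the variables and the function so that $R_x=R_y=\varepsilon=1$. The smoothness constants become

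$$k_x=\frac{L_xR_x^2}\varepsilon\ge64,\qquad k_y=\frac{L_yR_y^2}\varepsilon\ge64,\qquad k_{xy}=\frac{L_{xy}R_xR_y}\varepsilon.$$

The claimed complexity is $\Theta(\mathcal N_0)$, where $\mathcal N_0=\mathcal N(k_x,k_y,k_{xy})$.

**Lower bound.** Let $F\in\mathcal F(k_x/32,k_y/32,k_{xy}/32)$ with $1/2\le\|z^*\|\le1$. Then $32F$ belongs to the convex–concave class, and its gap at $z$ is at least

$$32\,[F(x,y^*)-F(x^*,y)]\ge16\|z-z^*\|^2.$$

A gap of at most $1$ thus implies $\|z-z^*\|^2\le\frac14\|z^*\|^2$. By Theorem 1(b), this requires $\Omega(\mathcal N_0)$ calls.

**Upper bound.** We use recursive regularization [1, 3]. Let $z_{-1}=0$ and $V_{-1}=V_F$, and let $z_{-1}^*\in\mathcal B$ be a saddle point. For $j\ge0$, define

$$V_j(z)=V_F(z)+\sum_{i=0}^j2^i(z-z_{i-1}).$$

This is the operator of a strongly convex–concave problem with condition numbers at most $(2+2^{-j}k_x,\ 2+2^{-j}k_y,\ 2^{-j}k_{xy})$. Let $z_j^*$ be its zero.

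Starting from $z_{j-1}$, Theorem 1(a) finds $z_j$ with

$$\|z_j-z_j^*\|\le\tfrac14\|z_{j-1}-z_j^*\|$$

in $O(1+2^{-j/2}\mathcal N_0)$ calls.

Monotonicity of $V_{j-1}$ gives $\langle z_{j-1}-z_j^*,\,z_j^*-z_{j-1}^*\rangle\ge0$. Hence $\|z_{j-1}-z_j^*\|\le\|z_{j-1}-z_{j-1}^*\|$. Since $\|z_{-1}^*\|\le2$, induction yields

$$\|z_j-z_j^*\|\le\tfrac12\,4^{-j},\qquad\|z_j-z_{j-1}\|\le3\cdot4^{-j}.$$

In particular, $\|z_J-z_{i-1}\|\le4^{1-i}$ for $0\le i\le J$.

Let $L=k_x+k_y+k_{xy}$, which is a Lipschitz constant of $V_F$, and take $J=\lceil\log_4L\rceil$. Then $\|z_J\|\le4$ and

$$\|V_F(z_J)\|\le(L+2^{J+1})\cdot\tfrac12\,4^{-J}+\sum_{i=0}^J2^i4^{1-i}\le10.$$

By convex–concavity,

$$\operatorname{Gap}(z_J)\le\max_{z'\in\mathcal B}\langle V_F(z_J),z_J-z'\rangle\le60.$$

The total number of calls is $O(J+\mathcal N_0)=O(\mathcal N_0)$. Running the procedure with $\varepsilon/60$ in place of $\varepsilon$ completes the proof. ∎

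## References

[1] Z. Allen-Zhu. How to make the gradients small stochastically: even faster convex and nonconvex SGD. NeurIPS, 2018.

[2] Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I, II. *Mathematical Programming* 184 (2020) and 185 (2021).

[3] L. Chen, L. Luo. Near-optimal algorithms for making the gradient small in stochastic minimax optimization. *JMLR*, 2024.

[4] A. Ibrahim, W. Azizian, G. Gidel, I. Mitliagkas. Linear lower bounds and conditioning of differentiable games. ICML, 2020.

[5] Y. Jin, A. Sidford, K. Tian. Sharper rates for separable minimax and finite sum optimization via primal-dual extragradient methods. COLT, 2022.

[6] D. Kim, J. Fessler. Optimizing the efficiency of first-order methods for decreasing the gradient of smooth convex functions. *Journal of Optimization Theory and Applications* 188 (2021).

[7] D. Kovalev, A. Gasnikov. The first optimal algorithm for smooth and strongly-convex-strongly-concave minimax optimization. NeurIPS, 2022. arXiv:2205.05653.

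[8] D. Kovalev, A. Gasnikov, P. Richtárik. Accelerated primal-dual gradient method for smooth and convex-concave saddle-point problems with bilinear coupling. NeurIPS, 2022. arXiv:2112.15199.

[9] T. Lin, C. Jin, M. I. Jordan. Near-optimal algorithms for minimax optimization. COLT, 2020. arXiv:2002.02417.

[10] R. Luo, A. Rodomanov, S. U. Stich. Efficient gradient methods for distributed saddle problems. arXiv:2605.18604, 2026.

[11] Y. Nesterov. *Lectures on Convex Optimization*. Springer, 2018.

[12] Y. Nesterov, A. Gasnikov, S. Guminov, P. Dvurechensky. Primal-dual accelerated gradient methods with small-dimensional relaxation oracle. *Optimization Methods and Software* 36 (2021).

[13] N. T. Nguyen, I. Dorofeev, I. Podlipnova, Y. Dorn, A. Gasnikov. Complexity of multiblock convex–concave saddle-point problems with general smooth coupling. arXiv:2610.12656, 2026.

[14] K. Thekumparampil, N. He, S. Oh. Lifted primal-dual method for bilinearly coupled smooth minimax optimization. AISTATS, 2022.

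[15] Y. Wang, J. Li. Improved algorithms for convex-concave minimax optimization. NeurIPS, 2020. arXiv:2006.06359.

[16] B. Woodworth, N. Srebro. Tight complexity bounds for optimizing composite objectives. NeurIPS, 2016.

[17] J. Zhang, M. Hong, S. Zhang. On lower iteration complexity bounds for the convex concave saddle point problems. *Mathematical Programming* 194 (2022). arXiv:1912.07481.

[18] Near-optimal single-loop predictor–corrector extragradient method for strongly convex–strongly concave minimax optimization. arXiv:2609.20327, 2026.
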